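\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathcal A}
\newcommand{\E}{\mathbb E}
\newcommand{\I}{\mathcal I}
\newcommand{\D}{\mathcal D}
\newcommand{\B}{\mathcal B}
\newcommand{\br}[1]{\langle #1\rangle}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Sharp Norm Estimates]{Sharp Norm Estimates for Radon Transforms on Grassmannians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 44A12; Secondary 52A40}
\keywords{Radon transforms, Grassmann manifolds, sharp constants, extremizers, geometric inequalities.}

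\begin{abstract}
We find the $L^p$-$L^q$ norm of the $j$-plane to $k$-plane transform in $\R^n$, and all its extremizers, for all $0\le j<k<n$ and every $p>1$ for which the transform is bounded. The endpoint case proves the inequality conjectured by Rubin and corrects the conjectured form of the extremizers. The case $j=0$ proves the Baernstein--Loss conjecture on the norm of the $k$-plane transform in the whole range of exponents. We also obtain a sharp affine invariant mixed norm estimate, a sharp inequality on compact Grassmannians, and Rubin's conjectured extension of the Busemann intersection inequality.
\end{abstract}

\maketitle

\section{Introduction}

Let $G_{n,k}$ and $\A_{n,k}$ denote the manifolds of linear and of affine $k$-dimensional subspaces of $\R^n$. We write a plane $\tau\in\A_{n,k}$ as $\xi+u$, or $(\xi,u)$, with direction $\xi\in G_{n,k}$ and $u\in\xi^\perp$, and we put $|\tau|=|u|$. Lebesgue spaces on $\A_{n,k}$ refer to the measure $d\tau=d_*\xi\,du$, in which $d_*\xi$ is rotation invariant and has total mass one.

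For $0\le j<k<n$, the {\it $(j,k)$-transform} of a function $f$ on $\A_{n,j}$ and the {\it Funk type transform} of a function $\varphi$ on $G_{n,j}$ are
\begin{align}
(R_{j,k}f)(\xi,u)&=\int_{\eta\subset\xi}\int_{\xi\cap\eta^\perp}f(\eta,u+z)\,dz\,d_\xi\eta,\label{defR}\\
(F_{j,k}\varphi)(\xi)&=\int_{\eta\subset\xi}\varphi(\eta)\,d_\xi\eta.\label{defF}
\end{align}
Here $d_\xi\eta$ is the invariant probability measure on the manifold $G_j(\xi)$ of $j$-dimensional subspaces of $\xi$. The operator $R_k=R_{0,k}$ is the usual $k$-plane transform.

The $L^p$-$L^q$ boundedness of $R_k$ was settled by Oberlin and Stein \cite{OS}, Drury \cite{Dru84} and Christ \cite{Chr84}. Drury \cite{Dru89} then treated $R_{j,k}$ and $F_{j,k}$. In 1997 Baernstein and Loss \cite{BL} conjectured that, for every $1<p\le(n+1)/(k+1)$, the norm of $R_k$ is attained at $(1+|x|^2)^{-(n-k)/(2(p-1))}$. They proved this for $q=2$, and for $k=2$ when the functions are radial or $q$ is an integer. At the endpoint $p=(n+1)/(k+1)$ the norm and the extremizers were found by Christ \cite{Chr14}, Drouot \cite{Dro} and Flock \cite{Fl16}, with the help of rearrangements. Flock \cite{Fl25} records the remaining cases as open and proves existence and smoothness of extremizers under integrality assumptions on the exponents. A flow approach to the planar endpoint problem is studied by Galanos \cite{Gal}.

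For $j\ge1$, Rubin \cite[Conjecture 2.4]{Ru} conjectured the endpoint norm and extremizers of $R_{j,k}$. He proved the lower bound for the norm and reduced the problem to one for $F_{j+1,k+1}$ \cite[Theorem 3.3]{Ru}. This led him to a conjectural inequality for sections of star sets \cite[Conjecture 4.2]{Ru}, which extends the Busemann intersection inequality.

We treat these problems together, without rearrangements. The guiding idea is to impose a center of mass condition and then test the second variation on coordinate functions. It comes from the work of Frank and Lieb \cite{FL1,FL2} on the Hardy--Littlewood--Sobolev inequality and goes back to Hersch \cite{He}. Our test functions are the entries of orthogonal projections. We apply them to maximizing sequences, so that existence of extremizers is a consequence of the argument.

\vskip 0.3 truecm

\noindent{\bf Plan of the Paper.} The norm estimates are stated and discussed in Section 2. Section 3 deals with the passage to compact Grassmannians and with the action of the linear group. The variational argument occupies Section 4. It is applied to mixed norms in Section 5 and to the operators (\ref{defR}), (\ref{defF}) in Section 6. Section 7 gives geometric consequences.

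\vskip 0.3 truecm

\noindent{\bf Main Results.} Theorem \ref{main} gives the norm and the extremizers of $R_{j,k}$ in the entire range of exponents. It contains the sharp inequalities conjectured in \cite{BL} and \cite[Conjecture 2.4]{Ru}. Theorem \ref{compact} is its compact counterpart. Both rest on the mixed norm estimate of Theorem \ref{mixed}. Corollary \ref{star} proves \cite[Conjecture 4.2]{Ru}.

\vskip 0.3 truecm

\noindent{\bf Notation.} We set $\br x=(1+|x|^2)^{1/2}$, and likewise for planes. For real $s>0$, let $\sigma_{s-1}=2\pi^{s/2}/\Gamma(s/2)$, so that
\begin{equation}\label{beta}
\int_{\R^d}\br x^{-s}\,dx=\frac{\sigma_{s-1}}{\sigma_{s-d-1}},\qquad s>d.
\end{equation}
The orthogonal projection onto $\xi$ is $P_\xi$. Matrices carry the inner product $Y\cdot Y'=\tr(Y^TY')$ and the corresponding norm $|Y|$. If $M$ is an invertible linear or affine map, $J_M(\tau)$ is the factor by which $M$ multiplies volume on the plane $\tau$. A {\it flag} is a pair $\eta\subset\xi$ with $\eta\in G_{n,j}$, $\xi\in G_{n,k}$. The invariant probability measure on flags is $d_*(\eta,\xi)=d_\xi\eta\,d_*\xi=d_\eta\xi\,d_*\eta$, and
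\[
(F^*_{j,k}g)(\eta)=\int_{\xi\supset\eta}g(\xi)\,d_\eta\xi
\]
is the adjoint of $F_{j,k}$. An {\it extremizer} is a nonzero function for which equality holds. Functions that agree almost everywhere are identified.

\section{Sharp Norm Estimates}

For integers $0<m<d$ and real $N>d$, put
\begin{equation}\label{const}
\Omega(d,m,N)=\big(\sigma_{N-m-1}^{\,d}\;\sigma_{N-d-1}^{-m}\;\sigma_{N-1}^{\,m-d}\big)^{1/N}.
\end{equation}

\subsection{Estimates on Affine and Compact Grassmannians}

\begin{theorem}\label{main}
Let $0\le j<k<n$,
\[
1<p\le\frac{n+1}{k+1},\qquad N=\frac{(n-k)p}{p-1},\qquad q=\frac{N}{N-n+j}.
\]
Then
\begin{equation}\label{mainineq}
\|R_{j,k}f\|_{L^q(\A_{n,k})}\le\Omega(n-j,n-k,N)\,\|f\|_{L^p(\A_{n,j})}.
\end{equation}

\noindent{\rm(i)} If $p<(n+1)/(k+1)$, the extremizers are exactly the functions
\begin{equation}\label{ext1}
f(\zeta)=c\,\big(r^2+\dist(x_0,\zeta)^2\big)^{-\frac{n-k}{2(p-1)}},
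\end{equation}
where $c\in\mathbb C\setminus\{0\}$, $r>0$, $x_0\in\R^n$.

\noindent{\rm(ii)} If $p=(n+1)/(k+1)$, the extremizers are exactly the functions
\begin{equation}\label{ext2}
f(\zeta)=c\,J_M(\zeta)^{-k-1}\,(1+|M\zeta|^2)^{-(k+1)/2},
\end{equation}
where $c\in\mathbb C\setminus\{0\}$ and $M$ is an invertible affine map of $\R^n$.
\end{theorem}

\begin{theorem}\label{compact}
If $1\le j<k<n$, then
\begin{equation}\label{compineq}
\|F_{j,k}\varphi\|_{L^{n/j}(G_{n,k})}\le\|\varphi\|_{L^{n/k}(G_{n,j})}.
\end{equation}
The extremizers are exactly the functions $c\,J_A(\eta)^{-k}$ with $c\ne0$ and $A\in GL(n,\R)$.
\end{theorem}

We make three comments.

\vskip 0.2 truecm

{\bf 1.} Theorem \ref{main} covers every pair of exponents for which $R_{j,k}$ is bounded, apart from $p=q=1$, where the norm is $1$ by Fubini's theorem. Indeed, dilations force the stated value of $q$. The indicator of the $\varepsilon$-neighborhood of $\{\zeta\subset\R^k:|\zeta|\le1\}$ gives
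\[
\varepsilon^{(k+1)(n-k)/q}\le C\varepsilon^{(j+1)(n-k)/p}.
\]
This requires $N\ge n+1$, that is, $p\le(n+1)/(k+1)$.

\vskip 0.2 truecm

{\bf 2.} At the endpoint we have $N=n+1$, and the constant in (\ref{mainineq}) is
\[
\big(\sigma_k^{n-j}\,\sigma_j^{k-n}\,\sigma_n^{j-k}\big)^{1/(n+1)},
\]
as predicted in \cite[Conjecture 2.4]{Ru}.

\vskip 0.2 truecm

{\bf 3.} The extremizers proposed in that conjecture lack the factor $J_M^{-k-1}$. For $j=0$ it equals $1$. For $j\ge1$ it cannot be omitted, because $\br{M\zeta}^{-k-1}$ is extremal only if $M$ is a similarity. To see this, suppose that $\br{M\zeta}=cJ_{M'}(\zeta)\br{M'\zeta}$. Minimizing over parallel planes gives $cJ_{M'}\equiv1$, so $M'$ is a similarity. Maximizing over planes through a point $x$ then gives $|Mx|=|M'x|$.

\subsection{A Mixed Norm Estimate}

For a function $g$ on $\A_{d,l}$, let
\[
\|g\|_{N,q}=\Big(\int_{G_{d,l}}\|g(\xi,\cdot)\|^N_{L^q(\xi^\perp)}\,d_*\xi\Big)^{1/N}.
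\]

\begin{theorem}\label{mixed}
Let $0<l<d$, $m=d-l$, let $N\ge d+1$ be real, and put $p=N/(N-m)$, $q=N/(N-d)$. Then
\begin{equation}\label{mixineq}
\|R_lf\|_{N,q}\le\Omega(d,m,N)\,\|f\|_{L^p(\R^d)}.
\end{equation}
The extremizers are exactly the functions $c\,\br{Mx}^{m-N}$, where $c\ne0$ and $M$ is an invertible affine map.
\end{theorem}

The case $N=d+1$ is the theorem of Christ, Drouot and Flock. We do not use it. The only earlier norm estimate we need is the result of \cite{Chr84} that
\begin{equation}\label{christ}
R_l:L^{(d+1)/(l+1)}(\R^d)\to L^{d+1}(\A_{d,l})\quad\text{is bounded}.
\end{equation}

\section{Compact Grassmannians and the Linear Group}

\subsection{Transition Formulas}

Write $\R^{n+1}=\R^n\oplus\R e$, where $e$ is the last coordinate vector. For $\tau\in\A_{n,k}$, let $\hat\tau\in G_{n+1,k+1}$ be the linear span of $\tau+e$. This identifies $\A_{n,k}$ with an open subset of full measure in $G_{n+1,k+1}$. By \cite[Lemma 3.1]{Ru}, if $\varphi(\hat\zeta)=\br\zeta^{k+1}f(\zeta)$, then
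\begin{equation}\label{trans}
(R_{j,k}f)(\tau)=\frac{\sigma_k}{\sigma_j}\,\frac{(F_{j+1,k+1}\varphi)(\hat\tau)}{\br\tau^{j+1}},
\qquad d_*\hat\tau=\frac{\sigma_k}{\sigma_n}\,\frac{d\tau}{\br\tau^{n+1}}.
\end{equation}
Hence the measure on incident pairs $\zeta\subset\tau$ defined by the form $\int g\,R_{j,k}f\,d\tau$ is a constant multiple of
\begin{equation}\label{pairs}
\br\zeta^{k+1}\br\tau^{n-j}\,d_*(\hat\zeta,\hat\tau).
\end{equation}
For $p=(n+1)/(k+1)$ and $q=(n+1)/(j+1)$, (\ref{trans}) also gives
\begin{equation}\label{ratio}
\frac{\|R_{j,k}f\|_q}{\|f\|_p}=\Omega(n-j,n-k,n+1)\,\frac{\|F_{j+1,k+1}\varphi\|_q}{\|\varphi\|_p}.
\end{equation}

\begin{lemma}\label{erg}
Let $0\le j<k\le n$. If measurable functions satisfy $\alpha_1(\eta)=\alpha_2(\xi)$ for almost every flag $\eta\subset\xi$, then they are constant.
\end{lemma}

\begin{proof}
Consider the function $U\mapsto\alpha_1(U\R^j)=\alpha_2(U\R^k)$ on $O(n)$. Up to null sets, it is unchanged by each right translation from $O(j)\times O(n-j)$ or $O(k)\times O(n-k)$. Together these subgroups contain a reflection and all rotations in two consecutive coordinates, so they generate $O(n)$. By Fubini's theorem the function is constant.
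\end{proof}

By (\ref{pairs}), the lemma also holds for incident affine planes.

\subsection{Normalization}

Let $A\in GL(n,\R)$ and $\delta=|\det A|$. The tangent space of $G_{n,k}$ at $\xi$ is $\mathrm{Hom}(\xi,\R^n/\xi)$, and $A$ multiplies volume on $\R^n/\xi$ by $\delta/J_A(\xi)$. Therefore the Jacobians of the induced maps are
\begin{equation}\label{jac}
\delta^kJ_A(\xi)^{-n}\ \text{ on }G_{n,k},\qquad\delta^{k+1}J_A(\xi)^{-n-1}\ \text{ on }\A_{n,k}.
\end{equation}

The next lemma provides the center of mass condition. Results of this kind are known in statistics as existence theorems for scatter estimators; see \cite{KT} for $j=1$ and \cite{AMR} for Grassmannians. We prove the version we need.

\begin{lemma}\label{center}
Let $\mu$ be an absolutely continuous probability measure on $G_{n,j}$, $0<j<n$, let $e$ be a unit vector, and let $\beta\ge0$. Suppose that $\beta=0$ or $j=1$. Then there is $A\in GL(n,\R)$ such that $A^Te=e$ and
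\[
\int P_{A\eta}\,d\mu(\eta)=\frac{j}{n+\beta}\,(I+\beta ee^T).
\]
\end{lemma}

\begin{proof}
The continuous function
\[
\Phi(A)=\frac{n+\beta}{j}\int\log J_A\,d\mu-\log|\det A|+\beta\log|(A^T)^{-1}e|
\]
is unchanged if $A$ is replaced by $cUA$ with $c>0$, $U\in O(n)$. Let the singular values of $A$ be $1=s_1\ge\dots\ge s_n$. Let $V$ be spanned by the first $j$ right singular vectors, and put $[\eta,V]=|\det(P_V|_\eta)|$. Then
\[
J_A(\eta)\ge s_1\cdots s_j\,\max\{[\eta,V],\,s_n^j\}.
\]
By absolute continuity there is $\varepsilon\in(0,1)$ such that, for every $V$,
\[
\mu\{\eta:[\eta,V]<\varepsilon\}\le\frac1{2j(n+\beta)}.
\]
Our hypothesis gives $\beta\log(s_1\cdots s_j)=0$. Hence
\[
\Phi(A)\ge\frac1j\sum_{i\le j<i'}\log\frac{s_i}{s_{i'}}+\frac{n+\beta}{j}\log\varepsilon+\frac{\log s_n}{2j}\ge\frac1{2j}\log\frac1{s_n}-C.
\]
Thus $\Phi$ has a minimizer $A$, and after replacing it by a suitable $cUA$ we have $A^Te=e$. Differentiating $\Phi((I+tY)A)$ at $t=0$ for all symmetric $Y$ gives the result.
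\end{proof}

\section{The Second Variation along Maximizing Sequences}

\subsection{A Variance Inequality}

Let $\pi_i:X\to X_i$ be finitely many measurable maps between $\sigma$-finite measure spaces, such that preimages of null sets are null. We regard functions on $X_i$ as functions on $X$. Fix $c_i\in(0,1)$. For a tuple $\rho=(\rho_i)$ of probability densities on the spaces $X_i$, put
\[
\I(\rho)=\int_X\prod_i\rho_i^{c_i},\qquad K=\sup_\rho\I(\rho),
\]
and assume that $0<K<\infty$.

Consider a {\it maximizing sequence}, that is, one with $\I(\rho)\to K$. We suppress its index; limits and the symbol $o(1)$ refer to this sequence. The symbols $\E$, $\Var$, $\Cov$ refer to the probability density $\I(\rho)^{-1}\prod\rho_i^{c_i}$ on $X$. For matrix-valued functions, $\Cov(Y,Y')=\E(Y\cdot Y')-\E Y\cdot\E Y'$ and $\Var Y=\Cov(Y,Y)$. Given functions $\phi_i$ on $X_i$, put
\[
\D(\phi)=\Var\Big(\sum_ic_i\phi_i\Big)-\sum_ic_i\Var\phi_i.
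\]

\begin{lemma}\label{second}
Uniformly over real functions $\phi_i$ bounded by a fixed constant,
\begin{equation}\label{var12}
\E\phi_i=\int_{X_i}\phi_i\rho_i+o(1),\qquad\D(\phi)\le o(1).
\end{equation}
The same holds for functions with values in real matrices of a fixed size.
\end{lemma}

\begin{proof}
Let $\rho_i^t$ be the probability density proportional to $e^{t\phi_i}\rho_i$, and let
\[
\Lambda(t)=\log\frac{\I(\rho^t)}{\I(\rho)}=\log\E\,e^{t\sum c_i\phi_i}-\sum_ic_i\log\int_{X_i}e^{t\phi_i}\rho_i.
\]
Then $\Lambda(0)=0$ and $\Lambda\le\varepsilon$, where $\varepsilon=\log(K/\I(\rho))\to0$. The derivatives $\Lambda''$ and $\Lambda'''$ are combinations of central moments of bounded functions, so they are uniformly bounded. Taylor's formula at $\pm t$ gives
\[
|\Lambda'(0)|\le\frac\varepsilon t+Ct,\qquad\Lambda''(0)\le\frac{2\varepsilon}{t^2}+Ct,\qquad t>0.
\]
Thus $|\Lambda'(0)|\le C\varepsilon^{1/2}$ and $\Lambda''(0)\le C\varepsilon^{1/3}$. The first bound, with only one $\phi_i$ different from zero, is the first assertion. Applied to $\phi_i$ and $\phi_i^2$, that assertion shows that $\Lambda''(0)=\D(\phi)+o(1)$, which gives the second. For matrices, sum over the entries.
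\end{proof}

\subsection{A Constancy Lemma}

In the rest of this section,
\[
0<j<k<n,\quad d=n-j,\quad m=n-k,\quad P=P_\eta,\quad Q=P_{\xi^\perp},
\]
where $\eta\subset\xi$ is a flag, and $\mathcal U$ is a connected open subset of full measure in $G_{n,j}$. For a measurable $g\ge0$ on $G_{n,k}$, put
\begin{equation}\label{HS}
H=F^*_{j,k}g,\qquad S(\eta)=\int_{\xi\supset\eta}g(\xi)\Big(Q-\frac md(I-P)\Big)\,d_\eta\xi.
\end{equation}
The matrix $S(\eta)$ measures how far $g$ is from being isotropic on the subspaces containing $\eta$. The following statement is in the spirit of Allard's constancy lemma for varifolds \cite{Al}; see also \cite{ADHRS}.

\begin{lemma}\label{constancy}
Let $1<r<\infty$. Suppose that, for a sequence of functions $g$, the functions $H$ are bounded in $L^r_{loc}(\mathcal U)$ and $S\to0$ in $L^r_{loc}(\mathcal U)$. Then, along a subsequence, $H$ converges in $L^r_{loc}(\mathcal U)$ to a constant.
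\end{lemma}

\begin{proof}
Give $G_{n,j}$ its standard metric, with tangent space $\mathrm{Hom}(\eta,\eta^\perp)$ at $\eta$. An operator $Y$ on $\eta^\perp$ acts on this space by left multiplication, which we denote by $L_Y$. The closed submanifold $G_j(\xi)$ is totally geodesic, since it is a component of the fixed point set of the reflection in $\xi$. The orthogonal projection onto its tangent space is $\mathrm{Id}-L_Q$.

Let $V$ be a smooth vector field with compact support in $\mathcal U$. The mean curvature of $G_j(\xi)$ vanishes, so the divergence theorem on this submanifold gives
\[
\int_{\eta\subset\xi}\big(\dv V-\tr(L_Q\nabla V)\big)\,d_\xi\eta=0.
\]
Multiply by $g(\xi)$ and integrate. Fubini's theorem applies because $H$ is locally integrable, and we obtain
\begin{equation}\label{div}
\Big(1-\frac md\Big)\int H\dv V\,d_*\eta=\int\tr(L_S\nabla V)\,d_*\eta.
\end{equation}

Let $1/r+1/r'=1$. By Bogovskii's theorem \cite[Lemma III.3.1]{Ga}, every $\psi\in C_c^\infty(B)$ with integral zero on a Euclidean ball $B$ is the divergence of a field $V\in C_c^\infty(B)$ with $\|V\|_{W^{1,r'}}\le C\|\psi\|_{r'}$. The same holds on a small coordinate ball $B\Subset\mathcal U$, because in coordinates $\dv V=\omega^{-1}\sum\partial_i(\omega V^i)$, where $\omega$ is the smooth positive volume density. Let $H_B$ be the mean of $H$ over $B$. By (\ref{div}) and duality,
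\[
\|H-H_B\|_{L^r(B)}\le C_B\|S\|_{L^r(B)}\to0.
\]
In particular, the means over two overlapping balls differ by $o(1)$. Pass to a subsequence for which the mean over one ball converges. Since $\mathcal U$ is connected, the assertion follows.
\end{proof}

\subsection{Convergence of Maximizing Sequences}

We now specialize the spaces $X$ and $X_1$. Let $X$ be the flag manifold with a measure $w_1(\eta)w_2(\xi)\,d_*(\eta,\xi)$, and let $X_1=\mathcal U$ with a measure $w(\eta)\,d_*\eta$. Here $w$ and $w_1$ are positive and continuous on $\mathcal U$, and $w_2$ is positive and measurable. Let $\pi_1(\eta,\xi)=\eta$, and suppose that the other maps $\pi_i$ depend only on $\xi$.

\begin{proposition}\label{conv}
Suppose that a maximizing sequence has the following properties.

{\rm(a)} The matrix $\int_{X_1}P\rho_1$ is fixed and invertible.

{\rm(b)} There are fixed bounded matrix-valued functions $Z_i$ on $X_i$ with
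\[
Z_1-\sum_ic_iZ_i=mP+d\,Q,\qquad\liminf\D(Z)\ge0.
\]
Then, along a subsequence, $\rho_1\to c\,(w_1/w)^{1/(1-c_1)}$ in $L^1_{loc}(\mathcal U)$ for some constant $c\ge0$.
\end{proposition}

\begin{proof}
Put $r=1/(1-c_1)$ and $g=w_2\prod_{i\ge2}\rho_i^{c_i}$. Define $H,S$ by (\ref{HS}), and let $h=(w_1/w)H$. Then $\I(\rho)=\int_{X_1}\rho_1^{c_1}h$. Replacing $\rho_1$ by an arbitrary density shows that $\|h\|_{L^r(X_1)}\le K$. Thus $h/K$ and $\rho_1^{1/r}$ lie in the unit ball of $L^r(X_1)$. Integration against $\rho_1^{c_1}$ is a functional of norm one whose values at both functions tend to $1$. By uniform convexity,
\begin{equation}\label{uc}
\|h/K-\rho_1^{1/r}\|_{L^r(X_1)}\to0.
\end{equation}

Define $Y=mI+(d/H)S$ where $0<H<\infty$, and $Y=mI$ elsewhere. This is a uniformly bounded function of $\eta$, and by (\ref{HS}) it is the conditional expectation of $mP+d\,Q$ given $\eta$. So $\Cov(mP+d\,Q,Y)=\Var Y$, and expanding the quadratic form gives
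\[
\D(Z_1-Y,Z_2,\dots)=\D(Z)+2c_1\Var Y-c_1(1-c_1)\Var Y.
\]
By Lemma \ref{second} and (b), we conclude that $\Var Y\to0$.

On flags $QP=0$, so $(Y-mI)P=0$. Consequently,
\[
(\E Y-mI)\,\E P=\E\big[(\E Y-Y)P\big]\to0.
\]
By (a) and Lemma \ref{second}, $\E P$ tends to an invertible matrix. Hence $\E Y\to mI$ and $\E|Y-mI|^2\to0$. Using Lemma \ref{second} again, together with the boundedness of $Y$, we get
\[
\int_{X_1}|Y-mI|^r\rho_1\to0.
\]
By (\ref{uc}), $h\,(Y-mI)\to0$ in $L^r(X_1)$, and therefore $S\to0$ in $L^r_{loc}(\mathcal U)$. Lemma \ref{constancy} and (\ref{uc}) complete the proof.
\end{proof}

\section{The Mixed Norm Estimate}

In this section we prove Theorem \ref{mixed}. Since $|R_lf|\le R_l|f|$, we may assume that $f\ge0$. Complex-valued extremizers are treated in Subsection \ref{phase}.

\subsection{A Trilinear Form}

Put $\beta=N-d-1\ge0$. Let $X=\R^d\times G_{d,l}$, and let $\pi_1,\pi_2,\pi_3$ send $(x,\xi)$ to
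\[
x\in\R^d,\qquad\tau=x+\xi\in\A_{d,l},\qquad\xi\in G_{d,l},
\]
respectively. Take
\[
c_1=\frac{N-m}N,\qquad c_2=\frac dN,\qquad c_3=\frac\beta N.
\]
If $\beta=0$, the third factor is omitted. Let $\rho_1=f^p$ with $\|f\|_p=1$. We have $c_2=1-1/q$, $qc_3=\beta/(\beta+1)$ and $q(\beta+1)=N$. Duality, first in $\rho_2$ and then in $\rho_3$, therefore gives
\[
\max_{\rho_2,\rho_3}\I(\rho)=\|R_lf\|_{N,q}.
\]
So $K$ is the best constant in (\ref{mixineq}). It is finite by H\"older's inequality and (\ref{christ}), because $\int_X\rho_1\rho_3=1$ and
\[
\rho_1^{c_1}\rho_2^{c_2}\rho_3^{c_3}=\Big(\rho_1^{\frac{l+1}{d+1}}\rho_2^{\frac d{d+1}}\Big)^{(d+1)/N}(\rho_1\rho_3)^{\beta/N}.
\]

Consider an invertible affine map with linear part $A$, and put $\delta=|\det A|$, $J=J_A(\xi)$. By (\ref{jac}), its Jacobian on $X$ is
\[
\delta^{l+1}J^{-d}=\delta^{c_1}\,(\delta^{l+1}J^{-d-1})^{c_2}\,(\delta^lJ^{-d})^{c_3}.
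\]
The three bases on the right are its Jacobians on $X_1,X_2,X_3$. Hence $\I(\rho)$ does not change when all the densities are pushed forward by the same affine map.

Now lift $x\in\tau$ to the flag $\hat x\subset\hat\tau$ in $\R^{d+1}=\R^d\oplus\R e$. These subspaces have codimensions $d$ and $m$. By (\ref{trans}) and (\ref{pairs}), we are in the setting of Proposition \ref{conv}, with $\mathcal U=\R^d$ and, up to constant factors,
\begin{equation}\label{weights}
w=\br x^{d+1},\qquad w_1=\br x^{l+1},\qquad(w_1/w)^{1/(1-c_1)}=\br x^{-N}.
\end{equation}
Here $P$ and $Q$ are the projections onto $\hat x$ and $\hat\tau^\perp$. A matrix $A\in GL(d+1,\R)$ with $A^Te=e$ acts affinely on $\R^d+e$. By Lemma \ref{center}, we may therefore move each term of a maximizing sequence by an affine map so that
\begin{equation}\label{normal}
\int_{\R^d}P\rho_1\,dx=\frac1N(I+\beta ee^T).
\end{equation}
This is condition (a) of Proposition \ref{conv}.

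\subsection{The Test Functions}

Let $T$ be the projection of $\R^{d+1}$ onto $\xi^\perp\cap\R^d$. Define
\[
Z_1=NP,\qquad Z_2=-NQ+\beta T,\qquad Z_3=-d\,T.
\]
These are functions of $x$, $\tau$ and $\xi$, respectively, and
\[
\sum_ic_iZ_i=(N-m)P-d\,Q.
\]
So the identity in condition (b) holds. The inequality in (b) is the main computation of the paper.

\begin{lemma}\label{key}
Assume (\ref{normal}), and put $t=\E(Qe\cdot e)$. Then
\[
\D(Z)\ge(d+1)(\beta+1)\Big(t-\frac mN\Big)^2+o(1).
\]
\end{lemma}

\begin{proof}
For two matrices, or two numbers, put
\[
\B(Y,Y')=|Y|^2+\beta|Y-Y'|^2-\frac\beta N|Y'|^2.
\]
This form is positive semidefinite, since its $2\times2$ coefficient matrix has first entry $\beta+1$ and determinant $\beta d/N$. Expanding $\D(Z)$ and using $N=\beta+d+1$, we find
\begin{equation}\label{expand}
\begin{split}
\D(Z)={}&-m(N-m)\Var P-2d(N-m)\Cov(P,Q)\\
&-d\,\E\B(Q,T)+d\,\B(\E Q,\E T).
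\end{split}
\end{equation}

At every point of $X$,
\[
|P|^2=1,\quad|Q|^2=|T|^2=m,\quad P\cdot Q=0,\quad Q\cdot T=m-Qe\cdot e.
\]
The last equality holds because $\xi\subset\hat\tau$, so the range of $Q$ lies in that of the projection $T+ee^T$. Also $\E P=(I+\beta ee^T)/N+o(1)$ by (\ref{normal}) and Lemma \ref{second}. Hence
\begin{gather*}
\Var P=\frac{d(N+\beta)}{N^2}+o(1),\qquad\Cov(P,Q)=-\frac{m+\beta t}N+o(1),\\
\E\B(Q,T)=m+2\beta t-\frac{\beta m}N.
\end{gather*}

The matrices $ee^T$ and $d^{-1/2}(I-ee^T)$ are orthonormal. The coordinates of $\E Q$ along them are $t$ and $d^{-1/2}(m-t)$, and those of $\E T$ are $0$ and $d^{-1/2}m$. Since $\B$ is positive semidefinite, dropping the remaining coordinates gives
\begin{align*}
d\,\B(\E Q,\E T)&\ge d\,\B(t,0)+\B(m-t,m)\\
&=d(\beta+1)t^2+(m-t)^2+\beta t^2-\frac{\beta m^2}N.
\end{align*}
Substitute these expressions in (\ref{expand}) and collect powers of $t$. The result is
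\[
\D(Z)\ge(d+1)(\beta+1)t^2-\frac{2m(N+\beta d)}N\,t+\frac{m^2(N-d)(N-\beta)}{N^2}+o(1).
\]
It remains to note that $N+\beta d=(N-d)(N-\beta)=(d+1)(\beta+1)$.
\end{proof}

\subsection{End of the Proof}

By Proposition \ref{conv} and (\ref{weights}), a maximizing sequence satisfying (\ref{normal}) has a subsequence with $\rho_1\to\rho_0=c\br x^{-N}$ in $L^1_{loc}(\R^d)$. We must rule out loss of mass at infinity. Since $Pe\cdot e=\br x^{-2}$, (\ref{normal}) gives
\[
\int\br x^{-2}\rho_1\,dx=\frac{N-d}N.
\]
The weight $\br x^{-2}$ vanishes at infinity, so the same equality holds for $\rho_0$. On the other hand, (\ref{beta}) gives
\[
\int\br x^{-2}\rho_0\,dx=\frac{N-d}N\int\rho_0\,dx.
\]
Thus $\int\rho_0=1$. It follows that $\rho_1\to\rho_0$ in $L^1(\R^d)$, and so $\rho_1^{1/p}\to\rho_0^{1/p}$ in $L^p(\R^d)$. Since $K<\infty$, the function $f_0=\br x^{m-N}$ is an extremizer. By (\ref{beta}),
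\begin{gather*}
(R_lf_0)(\tau)=\frac{\sigma_{N-m-1}}{\sigma_{N-d-1}}\,\br\tau^{d-N},\\
K=\frac{\sigma_{N-m-1}}{\sigma_{N-d-1}}\Big(\frac{\sigma_{N-1}}{\sigma_{N-m-1}}\Big)^{1/q}\Big(\frac{\sigma_{N-1}}{\sigma_{N-d-1}}\Big)^{-1/p}=\Omega(d,m,N).
\end{gather*}

If $f\ge0$ is any extremizer, the same argument applies to a constant maximizing sequence and gives $f=c\,f_0\circ M$. Conversely, all such functions are extremizers by affine invariance. \qed

\section{Transforms between Grassmannians}

We now prove Theorems \ref{main} and \ref{compact}. Put $d=n-j$, $m=n-k$, $l=k-j$. The exponents in Theorem \ref{main} are then $p=N/(N-m)$ and $q=N/(N-d)$, with $N\ge n+1$. We write $\Omega=\Omega(d,m,N)$. Until Subsection \ref{phase}, $f$ and $\varphi$ are nonnegative.

\subsection{The Inequalities}

We use induction on $j$. For $j=0$, (\ref{mainineq}) follows from (\ref{mixineq}), because $q\le N$. By (\ref{ratio}), the endpoint case of (\ref{mainineq}) with first index $j-1$ implies (\ref{compineq}) with first index $j$, for all $k$ and $n$. It therefore suffices to derive (\ref{mainineq}) from the dual form of (\ref{compineq}),
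\begin{equation}\label{dual}
\|F^*_{j,k}\psi\|_{n/m}\le\|\psi\|_{n/d}.
\end{equation}
For $j=0$, (\ref{dual}) is trivial, so what follows covers that case as well.

Let $f_\eta=f(\eta,\cdot)$, a function on the $d$-dimensional space $\eta^\perp$. For a flag $\eta\subset\xi$ and $u\in\xi^\perp$, put
\[
h_{\eta,\xi}(u)=\int_{\xi\cap\eta^\perp}f_\eta(u+z)\,dz,\qquad a(\eta,\xi)=\|h_{\eta,\xi}\|_{L^q(\xi^\perp)}.
\]
The map $\xi\mapsto\xi\cap\eta^\perp$ identifies $\{\xi:\xi\supset\eta\}$ with $G_l(\eta^\perp)$, and $h_{\eta,\xi}$ is the $l$-plane transform of $f_\eta$. By Theorem \ref{mixed},
\begin{equation}\label{fiber}
\Big(\int_{\xi\supset\eta}a(\eta,\xi)^N\,d_\eta\xi\Big)^{1/N}\le\Omega\,\|f_\eta\|_p.
\end{equation}
The exponents dual to $p$, $q$, $N$ are $N/m$, $N/d$, $N'=N/(N-1)$. Let $0\le g\in L^{N/d}(\A_{n,k})$ and $\gamma(\xi)=\|g(\xi,\cdot)\|_{N/d}$. Then
\begin{align}
\int g\,R_{j,k}f\,d\tau&\le\int a(\eta,\xi)\,\gamma(\xi)\,d_*(\eta,\xi)\label{s1}\\
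&\le\Omega\int\|f_\eta\|_p\,\big(F^*_{j,k}\gamma^{N'}\big)^{1/N'}\,d_*\eta\label{s2}\\
&\le\Omega\int\|f_\eta\|_p\,\big(F^*_{j,k}\gamma^{N/n}\big)^{n/N}\,d_*\eta\label{s3}\\
&\le\Omega\,\|f\|_p\,\big\|F^*_{j,k}\gamma^{N/n}\big\|_{n/m}^{n/N}\label{s4}\\
&\le\Omega\,\|f\|_p\,\|g\|_{N/d}.\label{s5}
\end{align}
Steps (\ref{s1}) and (\ref{s4}) are H\"older's inequality in $u$ and in $\eta$. Step (\ref{s2}) is H\"older's inequality in $\xi$ followed by (\ref{fiber}). Step (\ref{s3}) is Jensen's inequality, since $N'\le N/n$. Step (\ref{s5}) is (\ref{dual}). This proves (\ref{mainineq}) and completes the induction.

By (\ref{defR}), the computation at the end of Section 5 applies without change to $f_0(\zeta)=\br\zeta^{m-N}$. So this function gives equality in (\ref{mainineq}).

\subsection{Extremizers at the Endpoint}

Let $j\ge1$. We apply Section 4 to the flag manifold with $X_1=\mathcal U=G_{n,j}$, $X_2=G_{n,k}$, the invariant probability measures, and $c_1=k/n$, $c_2=d/n$. By (\ref{compineq}), $K=1$.

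Let $A\in GL(n,\R)$. Applying (\ref{jac}) on $G_{n,k}$ and on the fibers $G_j(\xi)$, we see that its Jacobian on flags is
\[
\delta^kJ_A(\xi)^{j-n}J_A(\eta)^{-k}=\big(\delta^jJ_A(\eta)^{-n}\big)^{c_1}\big(\delta^kJ_A(\xi)^{-n}\big)^{c_2}.
\]
So $\I$ is invariant under the linear group. Constants are extremal in (\ref{compineq}), and hence so are the functions $cJ_A^{-k}$.

Conversely, let $\varphi$ be an extremizer of norm one. Put $\rho_1=\varphi^{n/k}$ and choose $\rho_2$ with $\I(\rho)=1$. By Lemma \ref{center} with $\beta=0$, after a linear transformation we have $\int P\rho_1=(j/n)I$. Regard $\rho$ as a constant maximizing sequence. Then $\E P=(j/n)I$ by Lemma \ref{second}, and $\tr\E Q=m$. Therefore
\[
\Var P=\frac{jd}n,\qquad\Cov(P,Q)=-\frac{jm}n,\qquad\Var Q\le m-\frac{m^2}n=\frac{mk}n.
\]
Take $Z_1=nP$ and $Z_2=-nQ$. Then $Z_1-\sum c_iZ_i=mP+d\,Q$, and
\[
\D(Z)=-km\Var P-2kd\Cov(P,Q)-jd\Var Q\ge0.
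\]
Proposition \ref{conv} shows that $\rho_1$ is constant. Undoing the transformation by means of (\ref{jac}) gives $\varphi=cJ_A^{-k}$, as claimed in Theorem \ref{compact}.

Now let $j\ge0$. By (\ref{ratio}), the endpoint extremizers of $R_{j,k}$ are the functions $c\,(\br\zeta J_A(\hat\zeta))^{-k-1}$ with $A\in GL(n+1,\R)$. Multiplying $A$ on the left by a multiple of an orthogonal matrix, we may assume that $A^Te=e$. Then $A(x+e)=Mx+e$ for an invertible affine map $M$, and every such map arises in this way. If $x\in\zeta$ and $v_1,\dots,v_j$ is an orthonormal basis of the direction of $\zeta$, then $|v_1\wedge\dots\wedge v_j\wedge(x+e)|=\br\zeta$. Applying $A$ to this product gives
\[
\br\zeta\,J_A(\hat\zeta)=J_M(\zeta)\,\br{M\zeta}.
\]
This proves (\ref{ext2}).

\subsection{Extremizers below the Endpoint}

Let $N>n+1$. Since $N-m=(n-k)/(p-1)$, the functions (\ref{ext1}) are multiples of translates and dilates of $f_0$. So they are extremizers.

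Conversely, let $f$ be an extremizer and take $g=(R_{j,k}f)^{q-1}$. Then (\ref{s1})--(\ref{s5}) are equalities. Statements about $\eta$ and $\xi$ below hold almost everywhere.

By (\ref{s4}), $\|f_\eta\|_p^p$ is a positive constant multiple of $(F^*_{j,k}\gamma^{N/n})^{n/m}$. So if $f_\eta=0$, then $\gamma$ vanishes on $\{\xi\supset\eta\}$. If $f_\eta\ne0$, equality in (\ref{s3}) forces $\gamma$ to be constant on this set, because $N'<N/n$. By Lemma \ref{erg}, $\gamma$ is a positive constant, and hence so is $\|f_\eta\|_p$.

Equality in (\ref{s2}) now shows that $f_\eta$ is an extremizer in Theorem \ref{mixed} and that $a(\eta,\xi)$ does not depend on $\xi$. Write $f_\eta(v)=c\br{Mv}^{m-N}$ for this $\eta$. A change of variables shows that $a(\eta,\xi)$ is proportional to $J_M(\xi\cap\eta^\perp)^{-d/N}$. Thus $J_M$ is constant on $G_l(\eta^\perp)$. Since $0<l<d$, the singular values of the linear part of $M$ are all equal. Consequently,
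\[
f_\eta(v)=c_\eta\big(r_\eta^2+|v-v_\eta|^2\big)^{(m-N)/2},\qquad c_\eta,r_\eta>0,\quad v_\eta\in\eta^\perp.
\]
These parameters are uniquely determined by $f_\eta$ and are measurable in $\eta$.

It follows that $h_{\eta,\xi}(u)$ is proportional to $(r_\eta^2+|u-P_{\xi^\perp}v_\eta|^2)^{(d-N)/2}$. By equality in (\ref{s1}), it is also proportional to $(R_{j,k}f)(\xi,u)$. Hence, on flags, $r_\eta$ and $P_{\xi^\perp}v_\eta$ depend only on $\xi$. By Lemma \ref{erg}, $r_\eta$ is constant. So is $c_\eta$, because $\|f_\eta\|_p$ is constant.

It remains to find $x_0$ with $v_\eta=P_{\eta^\perp}x_0$. For almost every $y\in\R^n$, the number $v_\eta\cdot y$ depends only on $\xi$ as $\eta\subset\xi$ ranges over the flags in $y^\perp$. By Lemma \ref{erg} in $y^\perp$, it is a constant $\lambda(y)$. By Fubini's theorem, $\lambda$ is measurable and, for almost every $\eta$, agrees almost everywhere on $\eta^\perp$ with the linear function $v_\eta\cdot y$. Since $d\ge2$, we have the Blaschke--Petkantschin formula \cite[Section 7.2]{SW}
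\[
\int_{(\R^n)^2}\Psi\,dy\,dy'=c\int_{G_{n,j}}\int_{(\eta^\perp)^2}\Psi\,|y\wedge y'|^{j}\,dy\,dy'\,d_*\eta,\qquad\Psi\ge0.
\]
It shows that $\lambda(y+y')=\lambda(y)+\lambda(y')$ for almost all $(y,y')\in(\R^n)^2$. A measurable function with this property agrees almost everywhere with a linear function $x_0\cdot y$. Hence $v_\eta=P_{\eta^\perp}x_0$ and $|v-v_\eta|=\dist(x_0,\eta+v)$. This gives (\ref{ext1}).

\subsection{Complex-Valued Extremizers}\label{phase}

Let $R$ be the operator in any of Theorems \ref{main}--\ref{mixed}, and let $f$ be a complex-valued extremizer. Then $|f|$ is an extremizer, so it is positive, and $|Rf|=R|f|$. Therefore $f/|f|=Rf/|Rf|$ for almost every incident pair. By Lemma \ref{erg}, $f/|f|$ is constant. This completes the proofs of all three theorems. \qed

\section{Inequalities for Cross-Sections}

Let $V_k$ denote $k$-dimensional volume, and let $b_k$ be the volume of the unit ball in $\R^k$.

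\subsection{Affine Sections}

Applying Theorem \ref{main} to $f(\zeta)=V_j(S\cap\zeta)$, for which $(R_{j,k}f)(\tau)=V_k(S\cap\tau)$, gives the following inequality. Its endpoint case was stated conditionally in \cite{Ru}.

\begin{corollary}
For every measurable $S\subset\R^n$, with the parameters of Theorem \ref{main},
\[
\Big(\int_{\A_{n,k}}V_k(S\cap\tau)^q\,d\tau\Big)^{1/q}\le\Omega(n-j,n-k,N)\Big(\int_{\A_{n,j}}V_j(S\cap\zeta)^p\,d\zeta\Big)^{1/p}.
\]
\end{corollary}

\subsection{Central Sections}

Let $L$ be a star set with measurable radial function $\rho_L$, and let $s\in\R$. For $\xi\in G_{n,k}$, the dual volume $\tilde V_s(L\cap\xi)$ is $b_k$ times the mean of $\rho_L^s$ over the unit sphere of $\xi$. In particular, $\tilde V_k(L\cap\xi)=V_k(L\cap\xi)$.

\begin{corollary}\label{star}
If $1\le j<k<n$, then
\[
\int_{G_{n,k}}\tilde V_s(L\cap\xi)^{n/j}\,d_*\xi\le\Big(\frac{b_k}{b_j}\Big)^{n/j}\Big(\int_{G_{n,j}}\tilde V_s(L\cap\eta)^{n/k}\,d_*\eta\Big)^{k/j}.
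\]
When the right-hand side is finite and positive, equality holds if and only if $\tilde V_s(L\cap\eta)=cJ_A(\eta)^{-k}$ almost everywhere for some $c>0$ and $A\in GL(n,\R)$. In particular, it holds for centered balls.
\end{corollary}

\begin{proof}
Apply Theorem \ref{compact} to $\varphi(\eta)=\tilde V_s(L\cap\eta)/b_j$, for which $(F_{j,k}\varphi)(\xi)=\tilde V_s(L\cap\xi)/b_k$.
\end{proof}

The Busemann intersection inequality is the case $j=1$, $s=k=n-1$. Another extension of it keeps ellipsoids among the equality cases for every $j$.

\begin{corollary}
If $1\le j<k<n$ and $S\subset\R^n$ is a Borel set, then
\[
\int_{G_{n,k}}\Big(\int_{\eta\subset\xi}V_j(S\cap\eta)^k\,d_\xi\eta\Big)^{n/j}d_*\xi\le\Big(\int_{G_{n,j}}V_j(S\cap\eta)^n\,d_*\eta\Big)^{k/j}.
\]
Equality holds for every centered ellipsoid.
\end{corollary}

\begin{proof}
Apply Theorem \ref{compact} to $\varphi(\eta)=V_j(S\cap\eta)^k$. If $S=\{x:|Ax|\le1\}$, then $V_j(S\cap\eta)=b_j/J_A(\eta)$.
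\end{proof}

\end{document}
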